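\documentclass{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\M}{\mathcal M}
\newcommand{\N}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cone}{\mathcal C}
\newcommand{\iF}{\mathcal F}
\newcommand{\iK}{\mathcal K}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\ov}{\overline}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\tr}{tr}
\numberwithin{equation}{section}

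\begin{document}

\title[Approximation properties of duals of $C^*$-algebras]{Approximation properties of $C^*$-algebras and their duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the dual of the separable $C^*$-algebra $C^*_r(\Z^2\rtimes\SL_2(\Z))\otimes\iK(\ell_2)$ has the approximation property, but fails the bounded approximation property. Thus Grothendieck's theorem that a separable dual space with the approximation property has the metric approximation property does not extend to all dual spaces. The proof rests on a description of the bidual of the reduced crossed product of a nuclear $C^*$-algebra by a hyperbolic group. This description also shows that, up to quasi-equivalence, the regular representation is the only non-injective factor representation of $C^*_r(\F_2)$, and that the dual of this non-nuclear algebra has the metric approximation property.
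\end{abstract}

\maketitle

\section{Introduction and main results}\label{s:intro}

For Banach spaces $X$ and $Y$, write $\iF(X,Y)$ and $\iK(X,Y)$ for the spaces of finite rank and of compact operators from $X$ to $Y$. Oikhberg and Spinu \cite{OS} asked when two classical operator ideals agree on a $C^*$-algebra or on its dual, and what this says about the algebra. They treated ideals containing the compact operators, and many of their answers are governed by the structure of the bidual. Here we consider the ideals lying below the compact operators: the approximable, nuclear and integral ones. For these, the question leads to the approximation properties of Grothendieck \cite{Gr}.

A Banach space $X$ has the \emph{approximation property} (AP) if its identity is a limit of finite rank operators, uniformly on compact sets. It has the \emph{$C$-bounded approximation property} ($C$-BAP) if these operators can be chosen of norm at most $C$. We say that $X$ has the BAP if it has the $C$-BAP for some $C$. The $1$-BAP is called the \emph{metric approximation property} (MAP). Both AP and BAP compare operator ideals. The dual $X^*$ has the AP if and only if $\ov{\iF(X,Y)}=\iK(X,Y)$ for every $Y$. A space with the AP has the BAP if and only if the nuclear and integral norms are equivalent on its finite rank operators. See \cite{Ca,DF} for these facts.

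Grothendieck proved that the AP implies the MAP for separable dual spaces and for reflexive spaces. Figiel and Johnson \cite{FJ} showed that, for general Banach spaces, the AP does not imply the BAP. A Lipschitz-free example was found recently in \cite{OAI}. Whether the AP implies the MAP, or at least the BAP, for \emph{every dual space} is a problem going back to \cite{Gr}; see \cite[Problem 3.8]{Ca}. We know of no earlier solution. Our main result answers it in the negative. For
\[
\A=C^*_r(\Z^2\rtimes\SL_2(\Z))\otimes\iK(\ell_2),
\]
\emph{the dual $\A^*$ has the AP, while neither $\A$ nor $\A^*$ has the BAP} (Theorem \ref{t:main}).

The dual of a nuclear $C^*$-algebra has the MAP \cite{CE}. Haagerup \cite{Ha79} proved that the non-nuclear algebra $C^*_r(\F_2)$ has the MAP as well, while Szankowski \cite{Sz} proved that $B(\ell_2)$ fails the AP. The group $\Z^2\rtimes\SL_2(\Z)$ is not weakly amenable \cite{Ha16,Oz12}, but has the approximation property of Haagerup and Kraus \cite{HK}. Consequently, its reduced $C^*$-algebra separates the operator space versions of the AP and the BAP; see \cite{dlS} for a survey. These results on group algebras do not give the AP for their duals, which involve all tempered representations at once. Controlling those representations is our main task.

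After the preliminaries of Section \ref{s:prelim}, we prove in Section \ref{s:bidual} that, if a hyperbolic group $\Gamma$ acts on a unital nuclear $C^*$-algebra $\D$, then
\[
(\D\rtimes_r\Gamma)^{**}\cong(\D^{**}\rtimes\Gamma)\oplus\M,
\qquad\text{with $\M$ injective}
\]
(Theorem \ref{t:bidual}). In particular, a tempered representation of $\Gamma$ which is disjoint from the regular one generates an injective von Neumann algebra (Corollary \ref{c:reps}).

In Section \ref{s:AP}, we deduce that $(\D\rtimes_r\Gamma)^*$ has the AP (Theorem \ref{t:AP}). We also show that $C^*_r(\F_2)^*$ has the MAP, so this property of the dual does not characterize nuclearity (Corollary \ref{c:MAP}).

In Section \ref{s:BAP}, we show that the BAP constant of $M_k(C^*_r(\Z^2\rtimes\SL_2(\Z)))$ is at least $\sqrt k/2$ (Proposition \ref{p:lower}), and complete the proof of the main result. Section \ref{s:ideals} translates it back into the language of operator ideals.

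Several ideas come from earlier work. Lemmas \ref{l:cb} and \ref{l:min} adapt Haagerup's use of self-polar forms to characterize the weak expectation property, presented in \cite[Chapters 22--23]{Pi}. Lemma \ref{l:AO} is the Akemann--Ostrand property \cite{AO} with coefficients, and the passage from such a property to injectivity follows Ozawa \cite{Oz04}. Weak amenability and properties of Akemann--Ostrand type were combined in \cite{OP,PV} to study normalizers in finite von Neumann algebras. Our new step is to apply them to the part of the bidual that the regular representations do not see. The sectors in Section \ref{s:BAP} are those of the classical proof of relative property (T) for $\Z^2\rtimes\SL_2(\Z)$, as in \cite{Bu}.

All spaces are complex, and inner products are linear in the first variable. We use $\odot$ for the algebraic tensor product, and $\otimes$ for the minimal tensor product of $C^*$-algebras. The conjugate of a $C^*$-algebra $\A$ is denoted by $\ov\A$.

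\section{Preliminaries}\label{s:prelim}

\subsection{Approximation properties}

The AP passes to complemented subspaces and to finite direct sums. The $C$-BAP passes to contractively complemented subspaces. If $X^*$ has the AP, or the $C$-BAP, then so does $X$; see \cite{Ca}. We also need the following observation.

\begin{lemma}\label{l:AP}
Suppose a bounded net $(S_i)$ of operators on $X$ converges strongly to the identity, and each $S_i$ factors through a space with the AP. Then $X$ has the AP.
\end{lemma}

\begin{proof}
Since the net is bounded, it converges uniformly on compact sets. Each $S_i$ is itself a limit of finite rank operators, uniformly on compact sets.
\end{proof}

\subsection{Classes of algebras and groups}\label{ss:classes}

We use the following standard results, all of which can be found in \cite[Chapters 3, 9 and 10]{BO}.
\begin{enumerate}
\item[(F1)] A von Neumann algebra $\M\subset B(H)$ is semidiscrete (equivalently, injective) if and only if the product map $\M\odot\M'\to B(H)$ is continuous for the minimal norm. In this case $\M_*$ has the MAP. The bidual of a nuclear $C^*$-algebra is semidiscrete.
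\item[(F2)] (Kirchberg) An exact $C^*$-algebra $\A$ has property C: for every $C^*$-algebra $\B$, the canonical separately normal map $\A^{**}\odot\B^{**}\to(\A\otimes\B)^{**}$ is continuous for the minimal norm.
\item[(F3)] The reduced crossed product of an exact $C^*$-algebra by an exact group is exact.
\end{enumerate}

A countable group $\Gamma$ is \emph{weakly amenable} if there are finitely supported functions $m_i$ on $\Gamma$, tending to $1$ pointwise, whose Herz--Schur norms are bounded by a constant $\Lambda$. On any von Neumann crossed product by $\Gamma$, the map
\[
\widehat m_i:\sum_g x_gu_g\mapsto\sum_g m_i(g)x_gu_g
\]
is then normal, with $\|\widehat m_i\|_{cb}\leq\Lambda$. On a reduced $C^*$-crossed product, $\widehat m_i$ tends to the identity pointwise in norm.

The group $\Gamma$ is \emph{bi-exact} if it is exact, and there are probability measures $\zeta_g$ on $\Gamma$ ($g\in\Gamma$) such that
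\begin{equation}\label{eq:S}
\lim_{g\to\infty}\|\zeta_{sgt}-s\zeta_g\|_1=0\qquad(s,t\in\Gamma).
\end{equation}
Hyperbolic groups are bi-exact \cite[Chapter 15]{BO} and weakly amenable \cite{Oz08}. This applies to the virtually free group $\SL_2(\Z)$. For free groups, one can take $\Lambda=1$ \cite{dCH}.

\subsection{Standard forms}

Every von Neumann algebra $\M$ has a standard form $(H,J,H^+)$, see \cite{Ha75}. Here $J\M J=\M'$, and $H^+$ is a self-dual cone which spans $H$. This cone is fixed pointwise by $J$, and preserved by $aJaJ$ for $a\in\M$. Every positive normal functional is the vector functional of an element of $H^+$. For $\xi\in H^+$, the sesquilinear form
\[
s_\xi(a,b)=\la aJbJ\xi,\xi\ra=\la a\xi,Jb^*\xi\ra\qquad(a,b\in\M)
\]
is therefore positive, and $|s_\xi(a,b)|\leq\|a\xi\|\,\|b^*\xi\|$. It is the largest such form. This is due to Pusz and Woronowicz \cite{PW}, and we include a proof.

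\begin{lemma}\label{l:max}
Let $\B$ be a weak$^*$ dense $*$-subalgebra of $\M$, and let $\xi\in H^+$. Suppose $r$ is a hermitian form on $\B$ with $|r(a,b)|\leq\|a\xi\|\,\|b^*\xi\|$ for $a,b\in\B$. Then $r(a,a)\leq s_\xi(a,a)$ for $a\in\B$.
\end{lemma}

\begin{proof}
The algebra $\B$ is dense in $\M$ for the seminorm $\|a\xi\|+\|a^*\xi\|$, so we can assume $\B=\M$. Let $p\in\M$ be the support of the vector functional of $\xi$. Then $r(a,b)=0$ if $ap=0$ or $pb=0$. As $r$ is hermitian, the same holds if $pa=0$ or $bp=0$. Hence $r(a,b)=r(pap,pbp)$, and likewise for $s_\xi$. Passing to the standard form of $p\M p$ on $pJpJH$, we can assume that $\xi$ is cyclic and separating.

Let $\Delta$ be the modular operator of $\xi$. Then $Jb^*\xi=\Delta^{1/2}b\xi$, and $\M\xi$ is a core for $\Delta^{1/2}$. So $r$ induces a hermitian form $\tilde r$ on the domain of $\Delta^{1/2}$, with
\[
\tilde r(a\xi,b\xi)=r(a,b),\qquad|\tilde r(v,w)|\leq\|v\|\,\|\Delta^{1/2}w\|.
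\]
Put $q_n=1_{[0,n]}(\Delta)$. On $q_nH$ we have $\tilde r(v,w)=\la v,Xw\ra$, where $X$ is bounded, self-adjoint, and $X^2\leq\Delta q_n$. The square root is operator monotone, hence $X\leq|X|\leq\Delta^{1/2}q_n$. Thus
\[
\tilde r(q_na\xi,q_na\xi)\leq\la q_na\xi,\Delta^{1/2}q_na\xi\ra .
\]
Letting $n\to\infty$, we get $r(a,a)\leq\la a\xi,\Delta^{1/2}a\xi\ra=s_\xi(a,a)$.
\end{proof}

\section{Biduals of crossed products}\label{s:bidual}

In this section and the next, $\Gamma$ is a weakly amenable bi-exact group, acting by $\alpha$ on a unital nuclear $C^*$-algebra $\D$. Set
\[
\A=\D\rtimes_r\Gamma,\qquad\cP=\D^{**},\qquad\N=\cP\rtimes\Gamma .
\]
Denote by $u_g$ the canonical unitaries, and by $E:\N\to\cP$ the canonical normal conditional expectation, which maps $\A$ onto $\D$. The inclusion $\A\subset\N$ extends to a normal surjection $\A^{**}\to\N$. Let $\M$ be its kernel, so that $\A^{**}\cong\N\oplus\M$. Let $z\in\A^{**}$ be the unit of $\M$, and define $\pi:\A\to\M$ by $\pi(a)=za$.

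\begin{theorem}\label{t:bidual}
The von Neumann algebra $\M$ is injective.
\end{theorem}

For the proof, represent $\N$ and $\M$ in standard form on $H_\N$ and $H_\M$, writing $J$ for both conjugations. We compare two representations of $\A\odot\ov\A$:
\[
\kappa_\N(a\otimes\ov b)=aJbJ,\qquad\kappa_\M(a\otimes\ov b)=\pi(a)J\pi(b)J .
\]
Let $\cone$ be the set of finite sums $\sum_j a_j\otimes\ov{a_j}$, with $a_j\in\A$. It is a convex cone, contains the unit, and is closed under products and adjoints. Our goal is to show that $\kappa_\M$ is continuous for the minimal norm. We need three lemmas.

\begin{lemma}\label{l:cb}
If $t\in\cone$, and $\xi\in H_\M^+$ is a unit vector, then
\[
\la\kappa_\M(t)\xi,\xi\ra\leq2\Lambda^2\|\kappa_\N(t)\| .
\]
\end{lemma}

\begin{proof}
Let $\tilde\pi:\cP\to\M$ be the normal extension of $\pi|_\D$. With $m_i$ as in Section \ref{ss:classes}, define
\[
T_i:\N\to\M,\qquad T_i(x)=\sum_g m_i(g)\,\tilde\pi\big(E(xu_g^*)\big)\,\pi(u_g).
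\]
The sum is finite, so $T_i$ is normal. It agrees with $\pi\circ\widehat m_i$ on $\A$. By Kaplansky's density theorem, $\|T_i\|_{cb}\leq\Lambda$. Moreover, $T_i(a)\to\pi(a)$ in norm for $a\in\A$.

Fix $i$. By the factorization theorem for normal completely bounded maps, $T_i=V^*\rho(\cdot)W$, where $\rho$ is a normal representation of $\N$, and $\|V\|,\|W\|\leq\Lambda^{1/2}$. Choose $\eta\in H_\N^+$ so that
\[
\la x\eta,\eta\ra=\Lambda\la\rho(x)W\xi,W\xi\ra+\Lambda\la\rho(x)V\xi,V\xi\ra\qquad(x\in\N).
\]
Then $\|\eta\|^2\leq2\Lambda^2$, $\|T_i(x)\xi\|\leq\|x\eta\|$, and $\|T_i(x)^*\xi\|\leq\|x^*\eta\|$. Therefore the positive form $r(x,y)=s_\xi(T_ix,T_iy)$ on $\N$ satisfies $|r(x,y)|\leq\|x\eta\|\,\|y^*\eta\|$. For $t=\sum_j a_j\otimes\ov{a_j}$, Lemma \ref{l:max} gives
\[
\sum_j s_\xi(T_ia_j,T_ia_j)\leq\sum_j s_\eta(a_j,a_j)=\la\kappa_\N(t)\eta,\eta\ra\leq2\Lambda^2\|\kappa_\N(t)\| .
\]
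The left side tends to $\la\kappa_\M(t)\xi,\xi\ra$.
\end{proof}

Next recall the standard form of a discrete crossed product \cite{Ha78}. Let $\cP$ act in standard form on $H_\cP$, with conjugation $J_\cP$, and let $(v_g)$ be the canonical unitary implementation of the action. Then $H_\N=H_\cP\otimes\ell_2(\Gamma)$, and for $d\in\cP$ and $s\in\Gamma$,
\begin{align*}
d(\xi\otimes\delta_g)&=d\xi\otimes\delta_g,&u_s(\xi\otimes\delta_g)&=v_s\xi\otimes\delta_{sg},\\
JdJ(\xi\otimes\delta_g)&=J_\cP\alpha_g(d)J_\cP\xi\otimes\delta_g,&Ju_sJ(\xi\otimes\delta_g)&=\xi\otimes\delta_{gs^{-1}} .
\end{align*}
For a finite set $F\subset\Gamma$, let $q_F$ be the projection onto $H_\cP\otimes\ell_2(F)$.

\begin{lemma}\label{l:AO}
For every $t\in\A\odot\ov\A$, we have $\inf_F\|\kappa_\N(t)(1-q_F)\|\leq\|t\|_{\min}$.
\end{lemma}

\begin{proof}
Since $\D$ is nuclear, $d\otimes\ov b\mapsto dJbJ$ defines a representation of $\D\otimes\ov\A$ on $H_\N$. Together with the unitaries $u_s$, it is covariant for the action $\alpha\otimes\id$. By Fell's absorption principle, tensoring with the left regular representation $\lambda$ of $\Gamma$ yields a representation $\sigma$ of
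\[
(\D\otimes\ov\A)\rtimes_r\Gamma=\A\otimes\ov\A
\]
on $\ell_2(\Gamma)\otimes H_\N$. It is given by $\sigma(du_s\otimes\ov b)=\lambda_s\otimes du_sJbJ$.

With $\zeta_g$ as in \eqref{eq:S}, define an isometry
\[
U:H_\N\to\ell_2(\Gamma)\otimes H_\N,\qquad U(\xi\otimes\delta_g)=\zeta_g^{1/2}\otimes\xi\otimes\delta_g .
\]
Put $R(t)=\sigma(t)U-U\kappa_\N(t)$. If $t_0=d\otimes\ov{d'}$ with $d,d'\in\D$, then $R(t_0)=0$. If $t_1=u_s\otimes\ov{u_{s'}}$, then
\[
R(t_1)(\xi\otimes\delta_g)=\big((s\zeta_g)^{1/2}-\zeta_{sgs'^{-1}}^{1/2}\big)\otimes v_s\xi\otimes\delta_{sgs'^{-1}} .
\]
These vectors are orthogonal for different $g$. Hence
\[
\|R(t_1)(1-q_F)\|^2\leq\sup_{g\notin F}\|s\zeta_g-\zeta_{sgs'^{-1}}\|_1,
\]
which tends to $0$ as $F$ increases to $\Gamma$. Furthermore, $R(t_0t_1)=\sigma(t_0)R(t_1)$. The tensors $t_0t_1$ span a dense subspace of $\A\odot\ov\A$ for the projective norm, and $R$ is bounded for that norm. So $\|R(t)(1-q_F)\|\to0$ for every $t\in\A\odot\ov\A$. To finish, note that
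\[
\|\kappa_\N(t)(1-q_F)\|\leq\|\sigma(t)\|+\|R(t)(1-q_F)\| . \qedhere
\]
\end{proof}

\begin{lemma}\label{l:min}
Let $\xi\in H_\M^+$ be a unit vector, and put $f(t)=\la\kappa_\M(t)\xi,\xi\ra$. Suppose there is a constant $C$ such that $f(t)\leq C\|t\|_{\min}$ for $t\in\cone$. Then $f$ extends to a state of $\A\otimes\ov\A$.
\end{lemma}

\begin{proof}
Note that $f$ is non-negative on $\cone$. If $t\in\cone$ is self-adjoint, then
\[
f(t)^{2n}\leq f(t^{2n})\leq C\|t\|_{\min}^{2n}
\]
for every $n$, so $f(t)\leq\|t\|_{\min}$. For an arbitrary $t\in\cone$, apply this to $\frac12(t+t^*)+\|t\|_{\min}1$. This element belongs to $\cone$, and is positive in $\A\otimes\ov\A$. We obtain
\[
f(t)\leq\max_\omega\re\omega(t),
\]
where $\omega$ runs over the states of $\A\otimes\ov\A$. The functions $\omega\mapsto\re\omega(t)-f(t)$, for $t\in\cone$, thus form a convex cone of continuous affine functions on a compact convex set, and each has a non-negative maximum. By the minimax theorem, there is a single state $\omega$ with $\re\omega\geq f$ on $\cone$.

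The map $\gamma(a\otimes\ov b)=b\otimes\ov a$ extends to a conjugate linear $*$-automorphism of $\A\otimes\ov\A$, which fixes $\cone$ pointwise. Replacing $\omega$ by $\frac12(\omega+\ov{\omega\circ\gamma})$, we can assume that the form $r(a,b)=\omega(a\otimes\ov b)$ is hermitian. Set
\[
s(a,b)=f(a\otimes\ov b)=s_\xi(\pi(a),\pi(b)).
\]
The form $r-s$ is positive, and vanishes at $(1,1)$. By the Cauchy--Schwarz inequality, $r(a,1)=s(a,1)=\la\pi(a)\xi,\xi\ra$ for all $a$. Now use the Cauchy--Schwarz inequality for the state $\omega$:
\[
|r(a,b)|^2\leq\omega(a^*a\otimes1)\,\omega(1\otimes\ov{bb^*})=\|\pi(a)\xi\|^2\|\pi(b)^*\xi\|^2 .
\]
In particular, $r$ defines a hermitian form on $\pi(\A)$. Lemma \ref{l:max} gives $r(a,a)\leq s(a,a)$ for all $a$. Hence $r=s$, that is, $\omega$ extends $f$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:bidual}]
By Kaplansky's density theorem, there is a net of positive contractions $e_\beta\in\A$ converging to $z$ in the $\sigma$-strong topology of $\A^{**}$. The image of $z$ in $\N$ is $0$, and $E$ is normal. So $E(e_\beta)\to0$ weak$^*$ in $\cP=\D^{**}$, which means weakly in $\D$. Passing to convex combinations of tails, we can assume that
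\begin{equation}\label{eq:cut}
\|E(e_\beta)\|\to0,\qquad\pi(e_\beta)\to1\ \text{ strongly on }H_\M .
\end{equation}
For $g\in\Gamma$, we have $\|q_{\{g\}}e_\beta\|^2=\|E(e_\beta^2)\|\leq\|E(e_\beta)\|$. Therefore $\|q_Fe_\beta\|\to0$ for every finite $F\subset\Gamma$.

Fix $t\in\cone$, and put $t_\beta=t(e_\beta\otimes\ov{e_\beta})\in\cone$. Then $\kappa_\N(t_\beta)=\kappa_\N(t)e_\beta Je_\beta J$, so
\[
\|\kappa_\N(t_\beta)\|\leq\|\kappa_\N(t)(1-q_F)\|+\|\kappa_\N(t)\|\,\|q_Fe_\beta\| .
\]
By Lemma \ref{l:AO}, $\limsup_\beta\|\kappa_\N(t_\beta)\|\leq\|t\|_{\min}$. On the other hand, $\kappa_\M(t_\beta)\to\kappa_\M(t)$ strongly, by \eqref{eq:cut}. Applying Lemma \ref{l:cb} to $t_\beta$, we conclude that
\[
\la\kappa_\M(t)\xi,\xi\ra\leq2\Lambda^2\|t\|_{\min}
\]
for every unit vector $\xi\in H_\M^+$.

By Lemma \ref{l:min}, all these vector states are continuous for the minimal norm. View $\kappa_\M$ as a representation of $\A\otimes_{\max}\ov\A$. If $y$ is in the kernel of the quotient map onto $\A\otimes\ov\A$, then
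\[
\|\kappa_\M(y)\xi\|^2=\la\kappa_\M(y^*y)\xi,\xi\ra=0\qquad(\xi\in H_\M^+).
\]
As $H_\M^+$ spans $H_\M$, it follows that $\kappa_\M$ is a representation of $\A\otimes\ov\A$.

Extend $\kappa_\M$ to a normal representation of $(\A\otimes\ov\A)^{**}$. By (F3), $\A$ is exact. By (F2), we obtain a separately normal representation of $\A^{**}\odot\ov\A^{**}$, continuous for the minimal norm. Its restriction to $\M\odot\ov\M$ is $x\otimes\ov y\mapsto xJyJ$. Since $J\M J=\M'$, (F1) shows that $\M$ is injective.
\end{proof}

Recall that a unitary representation of $\Gamma$ is \emph{tempered} if it extends to $C^*_r(\Gamma)$. Taking $\D=\mathbb C$, we obtain:

\begin{corollary}\label{c:reps}
If $\Gamma$ is hyperbolic, then every tempered representation of $\Gamma$ which is disjoint from the regular representation generates an injective von Neumann algebra. In particular, for $2\leq n<\infty$, every factor representation of $C^*_r(\F_n)$ either generates an injective factor, or is quasi-equivalent to the regular representation.
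\end{corollary}

\begin{proof}
The von Neumann algebra generated by such a representation is a direct summand of $\M$. For the second statement, recall that $L(\F_n)$ is a factor.
\end{proof}

\section{The approximation property for duals of crossed products}\label{s:AP}

We keep the assumptions and the notation of Section \ref{s:bidual}.

\begin{theorem}\label{t:AP}
The dual of $\D\rtimes_r\Gamma$ has the AP.
\end{theorem}

\begin{proof}
We have $\A^*=\N_*\oplus_1\M_*$. By Theorem \ref{t:bidual} and (F1), $\M_*$ has the MAP. It remains to consider $\N_*$.

Let $S_i$ be the preadjoint of $\widehat m_i:\N\to\N$, so that $\|S_i\|\leq\Lambda$. For $\psi\in\cP_*$ and $g\in\Gamma$, define $\psi^g\in\N_*$ by $\psi^g(x)=\psi(E(xu_g^*))$. These functionals separate the points of $\N$, hence span a dense subspace of $\N_*$. Since $S_i\psi^g=m_i(g)\psi^g$, the net $(S_i)$ converges strongly to the identity.

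For $f\in\N_*$, define $f_g\in\cP_*$ by $f_g(x)=f(xu_g)$. Then
\[
S_if=\sum_g m_i(g)(f_g)^g .
\]
Thus $S_i$ factors through a finite direct sum of copies of $\cP_*$. This space has the AP, by (F1). Now apply Lemma \ref{l:AP}.
\end{proof}

If $\D=\mathbb C$, the operators $S_i$ have finite rank. This yields:

\begin{corollary}\label{c:MAP}
If $\Gamma$ is hyperbolic, then $C^*_r(\Gamma)^*$ has the BAP. For $2\leq n<\infty$, the dual of the non-nuclear $C^*$-algebra $C^*_r(\F_n)$ has the MAP.
\end{corollary}

\begin{remark}
Pisier \cite{PiS} showed that $L(\F_n)$ is isometric to a contractively complemented subspace of some $B(H)$. By Theorem \ref{t:bidual}, the same is true of $C^*_r(\F_n)^{**}$.
\end{remark}

\section{Failure of the bounded approximation property}\label{s:BAP}

The proof of Theorem \ref{t:AP} gives no bound on the norms of the approximating operators. In this section we show that, in general, no bound exists. Let
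\[
G=\Z^2\rtimes\SL_2(\Z),\qquad\A_0=C^*_r(G)=C(\T^2)\rtimes_r\SL_2(\Z).
\]

\begin{theorem}\label{t:main}
Suppose $\B$ is a nuclear $C^*$-algebra which contains a $*$-isomorphic copy of $M_k$ for every $k$, for instance $\B=\iK(\ell_2)$. Let $\A=\A_0\otimes\B$. Then $\A^*$ has the AP, but neither $\A$ nor $\A^*$ has the BAP.
\end{theorem}

\begin{remark}
The CAR algebra is an admissible choice of $\B$, and gives a unital example. Another choice is $C^*(S_\infty)$, where $S_\infty$ is the group of finitely supported permutations of $\mathbb N$. In that case $\A$ is the reduced $C^*$-algebra of the countable group $G\times S_\infty$.
\end{remark}

The theorem will follow from Theorem \ref{t:AP} and a quantitative estimate.

\begin{proposition}\label{p:lower}
If $M_k(\A_0)$ has the $C$-BAP, then $C\geq\sqrt k/2$.
\end{proposition}

We begin with a standard averaging argument.

\begin{lemma}\label{l:average}
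If $M_k(\A_0)$ has the $C$-BAP, then there is a net of finite rank operators $S$ on $\A_0$, converging strongly to the identity, with $\|\id_{M_k}\otimes S\|\leq C$.
\end{lemma}

\begin{proof}
For an operator $T$ on $M_k(\A_0)$, define $S$ on $\A_0$ by
\[
S(a)=k^{-2}\sum_{i,j}T(e_{ij}\otimes a)_{ij}.
\]
By Schur orthogonality,
\[
(\id_{M_k}\otimes S)(x)=\int_{U(k)}\int_{U(k)}w^*\,T(wxw')\,w'^*\,dw\,dw'\qquad(x\in M_k(\A_0)).
\]
Hence $\|\id_{M_k}\otimes S\|\leq\|T\|$. If $T$ has finite rank, then so does $S$. If $T$ tends strongly to the identity, then so does $S$.
\end{proof}

Let $u_g$ ($g\in G$) be the canonical unitaries of $\A_0$, let $\tau$ be its canonical trace, and let $E:\A_0\to C(\T^2)$ be the conditional expectation. Here $\T^2=\mathbb R^2/\Z^2$. For $v\in\Z^2$, we identify $u_v$ with the character $\theta\mapsto e^{2\pi i\la v,\theta\ra}$. An element $x\in\SL_2(\Z)$ acts on functions by $\alpha_xf=u_xfu_x^*=f\circ x^{\mathsf T}$.

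For a finite rank operator $S$ on $\A_0$, put
\[
\varphi_S(g)=\tau(u_g^*S(u_g))\qquad(g\in G).
\]
Then $|\varphi_S|\leq\|S\|$. Moreover $\varphi_S\in\ell_2(G)$, since $S$ has finite rank and the Fourier coefficients of any element of $\A_0$ are square summable. We can therefore define
\[
\beta_S(x,f,y)=\sum_{v\in\Z^2}\widehat f(v)\,\varphi_S(xvy)\qquad(x,y\in\SL_2(\Z),\ f\in L_2(\T^2)).
\]
This is a continuous linear functional of $f\in L_2(\T^2)$. Moving $x$ or $y$ past $v$, we see that
\begin{equation}\label{eq:move}
\beta_S(x,f,y)=\beta_S(1,\alpha_xf,xy)=\beta_S(xy,\alpha_{y^{-1}}f,1).
\end{equation}

\begin{lemma}\label{l:row}
Suppose $S$ has finite rank, and $\|\id_{M_k}\otimes S\|\leq C$. Let $g_1,\dots,g_k\in\SL_2(\Z)$, and let $f_1,\dots,f_k\in L_\infty(\T^2)$ satisfy $\sum_j|f_j|^2\leq1$ almost everywhere. Then
\[
\sum_{j=1}^k|\beta_S(1,f_j,g_j)|^2\leq C^2,\qquad\sum_{j=1}^k|\beta_S(g_j,f_j,1)|^2\leq C^2 .
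\]
\end{lemma}

\begin{proof}
The Fej\'er means of the functions $f_j$ satisfy the same hypothesis, and converge to them in $L_2$. So we can assume that each $f_j$ is a trigonometric polynomial. For such a polynomial $f$, write $f^\theta=f(\,\cdot-\theta)$. Then
\begin{equation}\label{eq:integral}
\beta_S(x,f,y)=\int_{\T^2}E\big(u_x^*\,S(u_xf^\theta u_y)\,u_y^*\big)(\theta)\,d\theta .
\end{equation}
Indeed, for $f=u_v$ we have $f^\theta=\ov{u_v(\theta)}\,u_v$, and the right side equals
\[
\tau\big(u_v^*u_x^*S(u_{xvy})u_y^*\big)=\varphi_S(xvy).
\]

Fix $\theta$. The row $(f_j^\theta u_{g_j})_{j=1}^k$ has norm at most $1$ in $M_k(\A_0)$. Apply $S$ to its entries, and multiply on the right by the diagonal unitary with entries $u_{g_j}^*$. Then apply the state $a\mapsto E(a)(\theta)$ to each entry. The result is a scalar row of Euclidean norm at most $C$. Integrating over $\theta$ and using \eqref{eq:integral}, we obtain the first inequality. For the second one, start with the column $(u_{g_j}f_j^\theta)_{j=1}^k$, and multiply on the left.
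\end{proof}

\begin{proof}[Proof of Proposition \ref{p:lower}]
Identify $\T^2$ with $[-\frac12,\frac12)^2$, and let $\delta=1/(6k+2)$. Split the square $\Omega=(-\delta,\delta)^2$ into the sectors
\[
Q=\{\theta\in\Omega:|\theta_2|\leq|\theta_1|\},\qquad Q'=\{\theta\in\Omega:|\theta_1|<|\theta_2|\}.
\]
Fix a smooth function $h$, supported in $\Omega$, with $0\leq h\leq1$ and $h(0)=1$. Then $h=f+f'$, where $f=h1_Q$ and $f'=h1_{Q'}$. For $1\leq j\leq k$, let
\[
x_j=\begin{pmatrix}1&-3j\\0&1\end{pmatrix},\qquad y_j=\begin{pmatrix}1&0\\3j&1\end{pmatrix}.
\]

The function $\alpha_{x_j}f$ vanishes outside the image of $Q$ under the map $\theta\mapsto(\theta_1,\theta_2+3j\theta_1)$. Since $(3k+1)\delta=\frac12$, this image lies in $(-\frac12,\frac12)^2$. Its points satisfy $|\theta_2-3j\theta_1|\leq|\theta_1|$. Hence, for different $j$, these images meet only at the origin, and $\sum_j|\alpha_{x_j}f|^2\leq1$ almost everywhere. Similarly, $\alpha_{y_j^{-1}}f'$ vanishes outside the image of $Q'$ under $\theta\mapsto(\theta_1+3j\theta_2,\theta_2)$, and $\sum_j|\alpha_{y_j^{-1}}f'|^2\leq1$ almost everywhere.

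Let $S$ be a member of the net from Lemma \ref{l:average}. By \eqref{eq:move}, Lemma \ref{l:row} and the Cauchy--Schwarz inequality,
\[
\frac1k\sum_{i=1}^k|\beta_S(x_i,f,y)|\leq\frac C{\sqrt k},\qquad
\frac1k\sum_{j=1}^k|\beta_S(x,f',y_j)|\leq\frac C{\sqrt k}
\]
for all $x,y\in\SL_2(\Z)$. Consequently,
\begin{equation}\label{eq:small}
\Big|\frac1{k^2}\sum_{i,j=1}^k\beta_S(x_i,h,y_j)\Big|\leq\frac{2C}{\sqrt k}.
\end{equation}
Along the net, $\varphi_S\to1$ pointwise, and $|\varphi_S|\leq C$. Since $\widehat h\in\ell_1(\Z^2)$, it follows that
\[
\beta_S(x_i,h,y_j)\to\sum_v\widehat h(v)=h(0)=1 .
\]
So \eqref{eq:small} gives $1\leq2C/\sqrt k$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Let $\tilde\B$ be the unitization of $\B$. Then
\[
\A_0\otimes\tilde\B=(C(\T^2)\otimes\tilde\B)\rtimes_r\SL_2(\Z),
\]
where the action on $\tilde\B$ is trivial. By Theorem \ref{t:AP}, the dual of this algebra has the AP. As $\A$ is a closed two-sided ideal in it, $\A^*$ is a direct summand of that dual. Thus $\A^*$ has the AP.

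By the injectivity of $M_k$, a copy of $M_k$ in $\B$ is the range of a completely contractive projection. Hence $M_k(\A_0)$ is contractively complemented in $\A$, for every $k$. Proposition \ref{p:lower} shows that $\A$ fails the BAP. Therefore $\A^*$ fails it too.
\end{proof}

\section{Compact, nuclear and integral operators}\label{s:ideals}

We conclude with the consequences of Theorem \ref{t:main} for operator ideals. Denote the ideals of nuclear and of integral operators by $\mathfrak N$ and $\mathfrak I$, and their norms by $\nu$ and $\iota$.

\begin{corollary}\label{c:ideals}
Let $\A$ be as in Theorem \ref{t:main}, and let $Y$ be a Banach space.
\begin{enumerate}
\item $\ov{\iF(\A,Y)}=\iK(\A,Y)$, and $\ov{\iF(Y,\A^*)}=\iK(Y,\A^*)$.
\item If $Z=\A$ or $Z=\A^*$, then $\mathfrak N(Z,Z)$ is not closed in $\mathfrak I(Z,Z)$.
\item Suppose $T:\A\to Y$ is weakly compact, strictly singular, or Dunford--Pettis. Then there is a net $(S_i)$ in $\iF(\A,\A)$, converging to the identity uniformly on compact sets, with $\limsup_i\|TS_i\|\leq\|T\|$.
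\end{enumerate}
\end{corollary}

\begin{proof}
(1) Each of the two equalities, required for all $Y$, is equivalent to the AP of $\A^*$.

(2) If $\mathfrak N(Z,Z)$ were closed, the open mapping theorem would give a constant $C$ with $\nu\leq C\iota$ on $\iF(Z,Z)$. Since $Z$ has the AP, we have $|\tr T|\leq\nu(T)$ for $T\in\iF(Z,Z)$. By trace duality,
\[
|\tr T|\leq C\iota(T)=\sup\{|\tr(ST)|:S\in\iF(Z,Z),\ \|S\|\leq C\}.
\]
By the bipolar theorem, the identity lies in the weak operator closure of the convex set $\{S\in\iF(Z,Z):\|S\|\leq C\}$, hence in its strong closure. So $Z$ has the BAP, contradicting Theorem \ref{t:main}.

(3) By \cite[Corollary 5.3]{OS}, strictly singular and Dunford--Pettis operators on a $C^*$-algebra are weakly compact. Lima and Oja \cite{LO} proved that, if $X^*$ has the AP, then a net as in (3) exists for every weakly compact operator on $X$.
\end{proof}

The conclusion of (3) for weakly compact operators is the \emph{weak metric approximation property} of \cite{LO}. Theorem \ref{t:main} shows that this property does not imply the BAP, even for separable $C^*$-algebras.

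\end{document}
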